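\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\Var}{\mathrm{Var}\,}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Linear variance for longest common subsequences over large alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take two independent words of $n$ letters, drawn uniformly from an alphabet of size $m$, and let $L_n$ be the length of their longest common subsequence. For every sufficiently large fixed $m$, we show that the variance of $L_n$ has order $n$ and that its largest point probability has order $n^{-1/2}$. For these alphabets this proves Waterman's conjecture and disproves the conjecture of Chv\'atal and Sankoff that the variance is $o(n^{2/3})$. The same conclusions hold for non-uniform letters whose probabilities are all $O(1/m)$. The proof uses a size-biased coupling for the number of repeated letters at short range in one of the words.
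\end{abstract}

\section{Introduction}

Consider two independent random words $\bX=(X_1,\ldots,X_n)$ and $\bY=(Y_1,\ldots,Y_n)$, whose letters are independent and take the value $x\in[m]:=\{1,\ldots,m\}$ with probability $p_x$. Let $L_n$ be the greatest length of a word that can be obtained from each of $\bX$ and $\bY$ by deleting letters. This is a standard measure of similarity in sequence comparison. The basic instance is the \emph{uniform case}, where $p_x=1/m$ for all $x$.

Chv\'atal and Sankoff \cite{CS} showed in the uniform case that $\E L_n/n$ converges, and Kiwi, Loebl and Matou\v{s}ek \cite{KLM} showed that the limit is asymptotic to $2m^{-1/2}$ for large $m$. The order of the fluctuations has been an open problem since 1975. It was conjectured in \cite{CS} that $\Var L_n=o(n^{2/3})$. Steele \cite{St} proved that $\Var L_n\le n$, and the competing conjecture that the variance is linear goes back to Waterman \cite{Wa}.

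Linear lower bounds have been proved in strongly asymmetric settings. Lember and Matzinger \cite{LM} treat binary words in which one letter is very rare, and Houdr\'e and Ma \cite{HM} treat general alphabets in which one letter has probability close to 1. In Bonetto and Matzinger \cite{BM}, one word uses a letter that is absent from the other. To our knowledge, there is no $m$ for which the variance in the uniform case has been bounded below by a positive power of $n$.

Here we prove that the variance is linear in the uniform case for all sufficiently large $m$. The alphabet is held fixed as $n\to\infty$. We deduce this from a stronger statement, namely that no value of $L_n$ has probability more than a constant times $n^{-1/2}$. Both results extend to non-uniform letters. Our method does not reach small alphabets, and in particular it does not settle the binary uniform case.

The starting point is the coupling used by Penrose \cite{Pen} to prove a Berry--Esseen bound for isolated balls in an urn model. There the number of non-isolated balls is size-biased by moving one ball into the urn of another. We regard the letters of $\bX$ as balls and the alphabet as the set of urns. Let $W$ count the pairs of equal letters of $\bX$ lying within distance $\eps m^{1/2}$ of each other. In the uniform case $W$ is size-biased by choosing a pair of positions within this distance at random and copying the first letter onto the second. If $\bX^s$ is the resulting word, then
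\begin{equation}\label{sb}
\E[(W-\E W)F(\bX,\bY)]=(\E W)\,\E[F(\bX^s,\bY)-F(\bX,\bY)]
\end{equation}
for every function $F$. In Stein's method $F$ is a function of $W$ (see \cite{GR}). We take it to be the indicator that $L_n$ exceeds a given level.

The right side of \eqref{sb} turns out to be substantially negative. A fresh letter lengthens the longest common subsequence with probability at least of order $m^{-1/2}$. A copy of a nearby letter can do so only if the original, or some letter between the two, is used as well, and we show that both possibilities are rare. The first is the harder to control, because an optimal common subsequence might seek out places where both words repeat the same letter. We show that it is too straight, on scales slightly larger than $m$, to visit many such places.

Deducing fluctuations from the biased effect of a random one-letter change is also the strategy of \cite{LM,HM}, where the change replaces a rare letter by a common one. The comparison of short words with random permutations comes from \cite{KLM}. The passage from a curved limit shape to straight optimal paths is familiar in percolation models; see \cite{NP,Jo}.

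\section{Results}

The distribution $\bp=(p_x,x\in[m])$ does not vary with $n$. Write
$$
Q_n:=\max_t P[L_n=t].
$$
We begin with the uniform case.

\begin{theo}\label{thm1}
There are absolute constants $m_0,c,C\in(0,\infty)$ such that in the uniform case, for every $m\ge m_0$,
\begin{equation}\label{varbd}
c\,m^{-3/2}\le\liminf_{n\to\infty}\frac{\Var L_n}{n}\le\limsup_{n\to\infty}\frac{\Var L_n}{n}\le1
\end{equation}
and
\begin{equation}\label{atombd}
\frac3{16}\le\liminf_{n\to\infty}n^{1/2}Q_n\le\limsup_{n\to\infty}n^{1/2}Q_n\le C\,m^{3/4}.
\end{equation}
\end{theo}

For general $\bp$, set
$$
\|\bp\|:=\max_x p_x,\qquad q:=\Big(\sum_x p_x^2\Big)^{-1}.
$$
Then $q\le m$, with equality in the uniform case, and $q$ plays the part of the alphabet size.

\begin{theo}\label{thm2}
Let $\gamma\ge1$. There are constants $q_0,c,C\in(0,\infty)$, depending only on $\gamma$, such that if
\begin{equation}\label{hyp}
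\|\bp\|\le\gamma/q\qquad\text{and}\qquad q\ge q_0,
\end{equation}
then \eqref{varbd} and \eqref{atombd} hold with $q$ in place of $m$.
\end{theo}

Condition \eqref{hyp} is satisfied whenever $\|\bp\|\le\gamma/m$ and $m\ge\gamma q_0$.

\begin{coro}\label{cor}
Assume \eqref{hyp}. Then $\E|L_n-\E L_n|^r=\Theta(n^{r/2})$ for every $r>0$. Moreover the sequence $n^{-1/2}(L_n-\E L_n)$ is tight, and each of its subsequential limits has a density bounded by $Cq^{3/4}$.
\end{coro}

\noindent{\em Remarks.}
The upper bound in \eqref{varbd} is Steele's, and the lower bound in \eqref{atombd} follows from it. The other two bounds are the new ones.

Houdr\'e and I\c{s}lak \cite{HI} give a central limit theorem for $L_n$ that is conditional on a lower bound for the variance. Theorem \ref{thm2} supplies such a bound, of the largest possible order. We do not use or reprove their result.

The value of $m_0$ given by our proof is very large. We also make no claim that the powers of $m$ in Theorem \ref{thm1} are best possible.

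\section{Lemmas}

From now on assume \eqref{hyp}, and put $u:=q^{1/2}$. The symbols $c$ and $C$ denote positive constants that depend only on $\gamma$ and may change from line to line. We increase $q_0$ whenever necessary. An event is \emph{typical} if it fails with probability $O(1/n)$ as $n\to\infty$. The constants implicit in $O(\cdot)$ may depend on $\bp$. By Chebyshev's inequality, a sum of at most $n$ bounded random variables with bounded range of dependence is typically within $\delta n$ of its mean, for any fixed $\delta>0$. By \eqref{hyp},
\begin{equation}\label{powers}
\sum_x p_x^k\le\gamma^{k-2}q^{-(k-1)},\qquad k\ge2.
\end{equation}

A \emph{match} of two words $\bx,\by$ is a pair $(i,j)$ with $x_i=y_j$. An \emph{alignment} is a sequence of matches that is strictly increasing in both coordinates. Let $L(\bx,\by)$ be the largest size of an alignment, and call alignments of this size \emph{optimal}. Thus $L_n=L(\bX,\bY)$. A \emph{step} of an alignment is a pair of consecutive matches $(i,j),(i',j')$. Its \emph{width} is $i'-i$ and its \emph{height} is $j'-j$. A \emph{box} is a product $I\times J$ of integer intervals, and its \emph{content} is the corresponding pair of subwords. Non-empty boxes $I_k\times J_k$ form a \emph{chain} if $I_k$ lies entirely to the left of $I_{k+1}$, and $J_k$ entirely to the left of $J_{k+1}$, for each $k$.

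We quote two results from the literature.

\begin{lemm}[\cite{BDJ}]\label{bdj}
Let $\lambda_N$ be the expected length of the longest increasing subsequence of a uniform random permutation of $N$ objects. Then $|\lambda_N-2N^{1/2}|\le CN^{1/6}$ for all $N\ge0$.
\end{lemm}

\begin{proof}
By Theorem 1.2 of \cite{BDJ}, $N^{-1/6}(\lambda_N-2N^{1/2})$ has a finite limit.
\end{proof}

\begin{lemm}[\cite{Ta}]\label{tal}
Let $L$ be the length of the longest common subsequence of two words whose letters are all independent. If $\tau\ge1$ and $\E L\le2\tau$, then
$$
P\big[|L-\E L|>\tau^{2/3}/2\big]\le C\exp(-c\tau^{1/3}).
$$
\end{lemm}

\begin{proof}
Changing one letter changes $L$ by at most 1, and for integer $b\ge1$ the event $L\ge b$ is certified by $2b$ letters. Talagrand's inequality, in the form of Theorem 2.29 of \cite{JLR}, therefore gives $P[L\le b-t]\,P[L\ge b]\le\exp(-t^2/(8b))$ for $t\ge0$. If $b_0$ is an integer median of $L$, then $b_0\le4\tau$, and
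$P[|L-b_0|\ge t]\le4\exp(-t^2/(8(b_0+t)))$ for integers $t\ge1$. Summing over $t$ gives $|\E L-b_0|\le C\tau^{1/2}$, and the result follows.
\end{proof}

Next we set up the coupling, in a form that allows for non-uniform letters. Let
$$
G:=\{x\in[m]:p_x\ge1/(2q)\}.
$$
For $h<i$, let $\bX^{hi}$ be the word obtained from $\bX$ by replacing its $i$th letter by $X_h$. Given an integer $1\le\ell\le u$, write $\sum_{h,i}$ for the sum over $\ell<i\le n$ and $i-\ell\le h<i$, and define
$$
T:=\sum_{h,i}\1\{X_h\in G\}\left(\frac{\1\{X_i=X_h\}}{p_{X_h}}-1\right).
$$
In the uniform case $T$ is $m$ times a centred count of repeated letters, and \eqref{stein} below is the identity \eqref{sb}.

\begin{lemm}\label{coupling}
For any function $F$ and any $h<i$,
\begin{equation}\label{bias}
\E\big[\1\{X_h\in G\}F(\bX^{hi},\bY)\big]=\E\big[\1\{X_i=X_h\in G\}\,p_{X_h}^{-1}F(\bX,\bY)\big].
\end{equation}
Consequently
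\begin{equation}\label{stein}
\E[TF(\bX,\bY)]=\sum_{h,i}\E\big[\1\{X_h\in G\}\big(F(\bX^{hi},\bY)-F(\bX,\bY)\big)\big].
\end{equation}
Also $\E T^2\le3n\ell q$.
\end{lemm}

\begin{proof}
To obtain \eqref{bias}, integrate out $X_i$ on the right side. Summing gives \eqref{stein}.

The $(h,i)$ term of $T$ has conditional mean zero given $X_1,\ldots,X_{i-1}$, so terms with different $i$ are orthogonal. Each term has second moment $\sum_{x\in G}(1-p_x)\le|G|\le2q$. Two distinct terms with the same $i$ are conditionally independent given $X_i$, and each has conditional mean $\1\{X_i\in G\}-P[X_1\in G]$. Their product therefore has mean at most 1. Hence $\E T^2\le n\ell(2q+\ell)\le 3n\ell q$.
\end{proof}

The following first moment bound limits how often any alignment can meet a rare configuration. For a word $\bx$ put $p(\bx):=\prod_ip_{x_i}$.

\begin{lemm}\label{chain}
Let $\mathcal B$ be a set of pairs of non-empty words, and let $\rho>0$ satisfy $\sum_{(\bx,\by)\in\mathcal B}p(\bx)p(\by)\le\rho$, where neither $\mathcal B$ nor $\rho$ depends on $n$. For two independent random words of length at most $n$, typically every chain of boxes with contents in $\mathcal B$ has at most $6n\rho^{1/2}$ members.
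\end{lemm}

\begin{proof}
Let $t=\lceil6n\rho^{1/2}\rceil$. There are at most $\binom nt^2$ choices for the lower left corners of a chain of $t$ boxes. The boxes involve disjoint sets of letters, so on summing over their contents we find that such a chain exists with probability at most
$\binom nt^2\rho^t\le(e^2n^2\rho/t^2)^t\le4^{-t}$.
\end{proof}

For short words, nearly all matches come from letters that occur just once in each word. This gives a quantitative form of the approximation in \cite{KLM}.

\begin{lemm}\label{short}
Let $L$ be the length of the longest common subsequence of independent random words of lengths $r$ and $s$, and put $v=rs/q$. If $rs(r+s)\le q^2$, then
$$
|\E L-2v^{1/2}|\le C(1+v)^{1/4}.
$$
\end{lemm}

\begin{proof}
Let $N_0$ be the number of matches. For any $r$ and $s$, \eqref{powers} gives
\begin{equation}\label{matches}
\E N_0=v,\qquad \Var N_0\le v+\gamma rs(r+s)q^{-2}.
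\end{equation}
Call a match isolated if no other match shares a coordinate with it, and let $N$ be the number of isolated matches. Then $\E[N_0-N]\le\gamma rs(r+s)q^{-2}\le\gamma$, so that
$$
\E|N^{1/2}-v^{1/2}|\le(\E|N-v|)^{1/2}\le C(1+v)^{1/4}.
$$
The law of the first word is invariant under permutations of its letters. Hence, given $N$, the relative order of the isolated matches is that of a uniform random permutation. The longest alignment made of isolated matches thus has mean length $\E\lambda_N$, and its length is within $N_0-N$ of $L$. Now apply Lemma \ref{bdj}, noting that $\E N^{1/6}\le v^{1/6}$.
\end{proof}

In the last two lemmas of this section, $\bX'$ is a random word of length $n-1$, independent of $\bY$.

\begin{lemm}\label{steps}
Fix $\eps\in(0,1]$. Typically, every alignment of $\bX'$ and $\bY$ has at most $13\eps^{1/3}n/u$ steps of width at most $\eps u$. The same holds with height in place of width.
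\end{lemm}

\begin{proof}
At most $\eps^{1/3}n/u$ steps have height greater than $\eps^{-1/3}u$. Any other step of width at most $\eps u$ spans a box whose two subwords have the same first letter and the same last letter. There are at most $\eps^{2/3}q$ possible shapes for this box, so Lemma \ref{chain} applies with $\rho=\eps^{2/3}/q$. The odd-numbered steps give a chain, as do the even-numbered ones, and each chain has at most $6\eps^{1/3}n/u$ members. The argument for height is the same.
\end{proof}

For $i\in[n]$, let $g_i=g_i(\bX',\bY)$ be the total probability of those letters whose insertion into $\bX'$, as the $i$th letter, increases $L(\bX',\bY)$. For $i>\ell$, let $R_i$ be the number of $h\in[i-\ell,i-1]$ with $X'_h\in G$.

\begin{lemm}\label{insert}
There is a constant $c_1\in(0,1)$, depending only on $\gamma$, with the following property. Let $\eps\in(0,1]$ and $\ell=\lfloor\eps u\rfloor$. If $q$ is large enough in terms of $\gamma$ and $\eps$, then typically
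$$
\sum_{i=\ell+1}^nR_ig_i\ge c_1n\ell/u.
$$
\end{lemm}

\begin{proof}
By \eqref{matches} and the second moment method, two words of length $\lceil u\rceil$ have a match with probability at least $1/3$. Cutting $\bX'$ and $\bY$ into blocks of this length shows that typically $L(\bX',\bY)\ge n/(4u)$. Fix an optimal alignment, and put $\eps_0=10^{-9}$ and $\ell_0=\lfloor\eps_0u\rfloor$. By Lemma \ref{steps}, typically at least $n/(5u)$ of its steps have both width and height greater than $\eps_0u$. Call these steps \emph{large}.

Since $\sum_{x\notin G}p_x^2\le1/(2q)$, we have $\sum_{x\in G}p_x^2\ge1/(2q)$, and so $P[X_1\in G]\ge1/(2\gamma)$. Call a window of $b$ consecutive letters \emph{rich} if it contains at least $b/(4\gamma)$ distinct letters of $G$. For $b\le u$, the expected number of such letters is at least $b/(2\gamma)-b^2/(2q)\ge b/(3\gamma)$. By the bounded differences inequality, a window of length $b\in\{\ell_0,\ell\}$ fails to be rich with probability at most $\exp(-b/(72\gamma^2))\le1/q$. So typically each word has at most $2n/q$ windows of each of these lengths that are not rich.

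A large step skips at least $\ell_0$ letters of $\bY$. By the above, for at least $n/(6u)$ large steps the first $\ell_0$ skipped letters form a rich window. Let $(i_1,j_1),(i_2,j_2)$ be such a step, and let $i_1<i\le i_2$. Inserting any of the skipped letters into $\bX'$ as the $i$th letter allows one more match. Hence
$$
g_i\ge\frac{\ell_0}{4\gamma}\cdot\frac1{2q}\ge\frac{\eps_0}{16\gamma u}.
$$
This holds for at least $\eps_0n/6$ values of $i$. All but $\ell+2n/q$ of them satisfy $i>\ell$ and $R_i\ge\ell/(4\gamma)$, which leaves at least $\eps_0n/7$ values. We may therefore take $c_1=\eps_0^2/(448\gamma^2)$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

A \emph{twin} of an alignment of $\bx$ and $\by$ is a pair of its matches $(i,j),(i',j')$, not necessarily consecutive, such that $0<i'-i\le u$ and $x_i=x_{i'}$. We need the following estimate, which is proved in Section \ref{sectwins}. Set $\alpha:=1/2000$.

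\begin{prop}\label{twins}
Typically, every optimal alignment of $\bX$ and $\bY$ has at most $Cnq^{-1-\alpha/2}$ twins.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm2}]
Define $\eps$ by $13\eps^{1/3}=c_1/4$, and let $\ell=\lfloor\eps u\rfloor$. Since $\eps$ depends only on $\gamma$, we may assume that Lemma \ref{insert} applies and that $\ell\ge\eps u/2$. In this proof we abbreviate $L(\bx,\bY)$ to $L(\bx)$.

Let $t$ be a most likely value of $L(\bX')$, and let $\pi:=P[L(\bX')=t]$. Deleting a letter lowers $L$ by 0 or 1, so
\begin{equation}\label{Qpi}
Q_n\le2\pi.
\end{equation}
Apply \eqref{stein} with $F=\1\{L>t\}$. Deleting the $i$th letter from $\bX$ or from $\bX^{hi}$ gives the same word, which we call $\bX^{-i}$. Subtracting $F(\bX^{-i},\bY)$ from both terms in each summand gives
\begin{equation}\label{AB}
-\E[T\1\{L_n>t\}]=A-B,
\end{equation}
where
\begin{align*}
A&:=\sum_{h,i}P[X_h\in G,\ L(\bX^{-i})=t,\ L(\bX)=t+1],\\
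B&:=\sum_{h,i}P[X_h\in G,\ L(\bX^{-i})=t,\ L(\bX^{hi})=t+1].
\end{align*}

The pair $(\bX^{-i},\bY)$ has the law of $(\bX',\bY)$ and is independent of $X_i$. Thus by Lemma \ref{insert},
\begin{equation}\label{Abd}
A=\E\Big[\1\{L(\bX')=t\}\sum_{i=\ell+1}^nR_ig_i\Big]\ge c_1\frac{n\ell}{u}\,\pi-O(1).
\end{equation}

To bound $B$, let $\widetilde\bX^{hi}$ be the word obtained from $\bX^{hi}$ by deleting its $h$th letter. It is a rearrangement of the independent letters $X_k$, $k\ne i$, so $(\widetilde\bX^{hi},\bY)$ also has the law of $(\bX',\bY)$. Write $B=B_1+B_2$, where $B_1$ is the contribution from the outcomes with $L(\widetilde\bX^{hi})=t+1$, and $B_2$ is the contribution from those with $L(\widetilde\bX^{hi})=t$.

Consider an outcome counted in $B_1$, and take any optimal alignment of $\widetilde\bX^{hi}$ and $\bY$. View it as an alignment of $\bX^{hi}$ and $\bY$, of size $t+1$, that avoids position $h$. It must use position $i$, because $L(\bX^{-i})=t$. It must also use a position strictly between $h$ and $i$. Indeed, if it did not, we could move the match at $i$ to the equal letter at $h$, and obtain an alignment of size $t+1$ avoiding $i$. So every optimal alignment of $\widetilde\bX^{hi}$ and $\bY$ has a step of width at most $\ell$ ending at position $i-1$ of $\widetilde\bX^{hi}$.

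Let $S$ be the number of steps of width at most $\ell$ in an optimal alignment of $\bX'$ and $\bY$, chosen by some fixed rule. There are $\ell$ values of $h$ for each $i$, and $S\le n$ always. Hence by Lemma \ref{steps} and the choice of $t$,
\begin{equation}\label{B1bd}
B_1\le\ell\,\E[S\,\1\{L(\bX')=t+1\}]\le\frac{c_1}4\,\frac{n\ell}{u}\,\pi+O(1).
\end{equation}

For an outcome counted in $B_2$, every optimal alignment of $\bX^{hi}$ and $\bY$ uses both $h$ and $i$, and these two matches form a twin. Let $U$ be the number of twins in an optimal alignment of $\bX$ and $\bY$, so that $U\le nu$ always. We use \eqref{bias} to return from $\bX^{hi}$ to $\bX$, noting that $p_x^{-1}\le2q$ on $G$. With Proposition \ref{twins} and \eqref{Qpi}, this gives
\begin{equation}\label{B2bd}
B_2\le2q\,\E[U\,\1\{L_n=t+1\}]\le Cnq^{-\alpha/2}\pi+O(1)\le\frac{c_1}4\,\frac{n\ell}{u}\,\pi+O(1).
\end{equation}
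The last inequality holds for large $q$ because $\ell/u\ge\eps/2$.

By \eqref{AB}--\eqref{B2bd} and Lemma \ref{coupling},
$$
\frac{c_1}2\,\frac{n\ell}{u}\,\pi\le\E|T|+O(1)\le(3n\ell q)^{1/2}+O(1).
$$
Using \eqref{Qpi} and $\ell\ge\eps q^{1/2}/2$, we conclude that
\begin{equation}\label{Qfinal}
Q_n\le Cq^{3/4}n^{-1/2}+O(1/n).
\end{equation}

Finally, let $\sigma_n^2=\Var L_n$. Since $L_n$ is integer-valued, Chebyshev's inequality gives
$$
3/4\le P[|L_n-\E L_n|\le2\sigma_n]\le(4\sigma_n+1)Q_n.
$$
Together with \eqref{Qfinal} this gives the lower bound on the variance. Together with the bound $\sigma_n^2\le n$ of \cite{St} it gives the lower bound on $Q_n$.
\end{proof}

Theorem \ref{thm1} is the case $\gamma=1$, $q=m$ of Theorem \ref{thm2}.

\begin{proof}[Proof of Corollary \ref{cor}]
The bounded differences inequality gives $P[|L_n-\E L_n|\ge t]\le2e^{-t^2/n}$. This yields tightness and the upper bounds on moments. By \eqref{Qfinal}, $L_n$ lies in any given interval of length $\delta n^{1/2}$ with probability at most $Cq^{3/4}\delta+o(1)$. This yields the bound on the density and the lower bounds on moments.
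\end{proof}

\section{Counting twins: proof of Proposition \ref{twins}}\label{sectwins}

Say that a family of twins of an alignment is \emph{separated} if the intervals $[i,i']$ that they span in the first word are pairwise disjoint. Put $k:=8/\alpha$. Call a pair of words \emph{bad} if one of its optimal alignments has $k$ separated twins. Most of the work goes into the following lemma, in which $n$ plays no part.

\begin{lemm}\label{bad}
If $1\le r,s\le q^{1+\alpha}$, then independent random words of lengths $r$ and $s$ form a bad pair with probability at most $2q^{-8}$.
\end{lemm}

\begin{proof}
We shall find a deterministic set $\mathcal C$ of quadruples $(i,j,i',j')$ with $i<i'$ and $j<j'$, satisfying
\begin{equation}\label{cand}
\gamma^2q^{-3}|\mathcal C|\le q^{-\alpha},
\end{equation}
such that with probability at least $1-q^{-8}$ every twin of every optimal alignment lies in $\mathcal C$. This suffices. Indeed, by \eqref{powers} the four letters indexed by a quadruple agree with probability at most $\gamma^2q^{-3}$. Separated twins involve disjoint sets of letters, so the probability of finding $k$ of them in $\mathcal C$ is at most $q^{-\alpha k}=q^{-8}$.

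If $rs<q^{7/5}$, take $\mathcal C$ to be the set of all quadruples. Then $|\mathcal C|\le q^{14/5}$ and \eqref{cand} holds. So assume $rs\ge q^{7/5}$, and put
$$
M:=(rs/q)^{1/2},\qquad\xi:=r/M,\qquad\zeta:=s/M.
$$
Then
\begin{equation}\label{scales}
q^{1/5}\le M\le q^{1/2+\alpha},\qquad\xi\zeta=q,\qquad\min(\xi,\zeta)\ge q^{1/5-\alpha}.
\end{equation}
For a box $\Lambda\subset[r]\times[s]$ with side lengths $r',s'\ge0$, define its \emph{scaled sides} $a=r'/\xi$ and $b=s'/\zeta$, its \emph{size} $\tau=a+b$, and, if $\tau>0$, its \emph{tilt} $z=(a-b)/\tau$. Write $L(\Lambda)$ for the value of $L$ on its content. The whole box has size $2M$ and tilt 0.

We extend an alignment to a lattice path from $(0,0)$ to $(r,s)$. The path moves diagonally from $(i-1,j-1)$ to $(i,j)$ at each match $(i,j)$ of the alignment, and otherwise makes unit moves to the right or upwards. Each move has size at most 1. A piece of the path from $(i,j)$ to $(i',j')$ determines the box $(i,i']\times(j,j']$. If the alignment is optimal, the value of $L$ on this box is the number of diagonal moves in the piece. Thus $L$ is additive over consecutive pieces of an optimal path.

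\medskip\noindent{\em Step 1: small boxes.}
If $\tau\le q^{1/20}$, then by \eqref{scales},
$$
r's'(r'+s')q^{-2}=ab(a/\zeta+b/\xi)\le\tau^3q^{-1/5+\alpha}\le1.
$$
So Lemma \ref{short} applies with $v=ab$, and gives $|\E L(\Lambda)-2(ab)^{1/2}|\le C\tau^{1/2}$ when also $\tau\ge1$. Let $\mathcal G$ be the event that
\begin{equation}\label{small}
|L(\Lambda)-2(ab)^{1/2}|\le\tau^{2/3}\quad\text{for all boxes with }\tfrac12q^{\alpha/12}\le\tau\le q^{1/20}.
\end{equation}
There are at most $q^5$ boxes, so Lemma \ref{tal} gives
$P[\mathcal G^c]\le Cq^5\exp(-cq^{\alpha/36})\le q^{-8}$.
The remaining steps are deterministic, and we assume that $\mathcal G$ holds.

\medskip\noindent{\em Step 2: larger boxes.}
With $\beta:=1/36$, we claim that
\begin{equation}\label{shape}
|L(\Lambda)-2(ab)^{1/2}|\le C\tau^{1-\beta}\quad\text{for all boxes with }\tau\ge q^\alpha.
\end{equation}
Put $w=\tau^{1/12}$, so that $\tau w^{-1/3}=\tau^{1-\beta}$. Since $q^\alpha\le\tau\le2q^{1/2+\alpha}$, the estimate \eqref{small} covers all sizes in $[w/2,3w]$.

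For the upper bound, cut an optimal path for $\Lambda$ into pieces with sizes $\tau_\nu=a_\nu+b_\nu\in[w,3w]$. By \eqref{small} and the Cauchy--Schwarz inequality,
$$
L(\Lambda)\le\sum_\nu\big(2(a_\nu b_\nu)^{1/2}+\tau_\nu^{2/3}\big)\le2(ab)^{1/2}+\tau w^{-1/3}.
$$

For the lower bound, let $d=\lfloor\tau/w\rfloor$, and place $d$ boxes with side lengths $\lfloor r'/d\rfloor$ and $\lfloor s'/d\rfloor$ corner to corner inside $\Lambda$. Their scaled sides $a',b'$ fall short of $a/d,b/d$ by at most 1. Hence their size lies in $[w/2,2w]$, and $ab/d^2-a'b'\le\tau/d\le2w$. Therefore
$$
L(\Lambda)\ge d\Big(\frac{2(ab)^{1/2}}d-2(2w)^{1/2}-(2w)^{2/3}\Big)\ge2(ab)^{1/2}-C\tau w^{-1/3}.
$$
This proves \eqref{shape}.

\medskip\noindent{\em Step 3: optimal paths are straight.}
We have $2(ab)^{1/2}=\tau f(z)$, where $f(z)=(1-z^2)^{1/2}$, and $f(z)+z^2/2$ is concave on $[-1,1]$. Suppose that a piece of an optimal path, of size $\tau$ and tilt $z$, is split into two pieces with sizes $\tau_1,\tau_2\ge q^\alpha$ and tilts $z_1,z_2$. Then $\tau z=\tau_1z_1+\tau_2z_2$. By concavity, the additivity of $L$ and \eqref{shape},
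\begin{equation}\label{bend}
\tau_1(z_1-z)^2+\tau_2(z_2-z)^2\le2\big(\tau f(z)-\tau_1f(z_1)-\tau_2f(z_2)\big)\le C\tau^{1-\beta}.
\end{equation}

First split the whole path at one of its vertices $(i,j)$. Then $|i/\xi-j/\zeta|=\tau_1|z_1|=\tau_2|z_2|$. If $\tau_1,\tau_2\ge q^\alpha$, this is at most $CM^{1-\beta/2}$ by \eqref{bend}. Otherwise it is at most $q^\alpha$, so the same bound holds. Multiplying by $\zeta$ and using $M\ge q^{1/5}$, we obtain
\begin{equation}\label{strip}
|j-is/r|\le Csq^{-1/360}.
\end{equation}

Next, split the path repeatedly. Any piece of size $\tau\ge3q^\alpha$ is cut at a vertex into two pieces with sizes in $[\tau/3,2\tau/3]$. The final pieces have sizes in $[q^\alpha,3q^\alpha)$. By \eqref{bend}, cutting a piece of size $\tau$ changes the tilt by at most $C\tau^{-\beta/2}$. The sizes of the successive pieces containing a given final piece grow by a factor of at least $3/2$. So every final piece has $|z|\le Cq^{-\alpha\beta/2}\le1/2$, and hence $b\le3a$.

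The path between two vertices $(i,j)$ and $(i',j')$, taken in order, consists of complete final pieces and parts of at most two others. Thus $(j'-j)/\zeta\le3(i'-i)/\xi+6q^\alpha$. Since $\zeta=u(s/r)^{1/2}$, it follows that
\begin{equation}\label{stretch}
j'-j\le3us/r+6q^\alpha u(s/r)^{1/2}\qquad\text{if }i'-i\le u.
\end{equation}

\medskip\noindent{\em Step 4: counting.}
Let $\mathcal C$ consist of the quadruples with $i'-i\le u$ that satisfy \eqref{strip} and \eqref{stretch}. On $\mathcal G$, it contains every twin of every optimal alignment. Note that $sq^{-1/360}\ge1$, because $s\ge q^{2/5-\alpha}$. Choosing $i,j,i',j'$ in turn gives
\begin{align*}
|\mathcal C|&\le r\cdot Csq^{-1/360}\cdot u\cdot\big(3us/r+6q^\alpha u(s/r)^{1/2}\big)\\
&\le Cq^{1-1/360}\big(s^2+q^\alpha s(rs)^{1/2}\big)\le Cq^{3+3\alpha-1/360}.
\end{align*}
Since $4\alpha<1/360$, this gives \eqref{cand} for large $q$.
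\end{proof}

\begin{proof}[Proof of Proposition \ref{twins}]
We first discard the twins in places where $\bX$ has unusually many repeats. For $i\in[n]$, let $D_i$ be the number of pairs of positions in $[i-u,i+2u]\cap[n]$ that carry equal letters of $\bX$. Then $D_i$ bounds the number of twins of an alignment that start at $i$. It also bounds the number of its twins whose intervals meet that of a given twin starting at $i$, the given twin included.

Every fixed moment of $D_i$ is bounded by a constant that depends only on $\gamma$ and the order of the moment. To see this, expand the power and group the terms by the graph that the pairs form. A graph with $v$ vertices and no isolated vertex has at most $v/2$ components. It can be placed in at most $(4u)^v$ ways, and by \eqref{powers} each placement contributes at most $\gamma^vq^{-v/2}$.

Put $K=q^{\alpha/2}$. A sufficiently high moment gives $\E[D_i\1\{D_i>K\}]\le q^{-2}$. So typically
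\begin{equation}\label{crowded}
\sum_{i=1}^nD_i\1\{D_i>K\}\le2nq^{-2}.
\end{equation}
Let $\mathcal B$ be the set of bad pairs of words with both lengths at most $q^{1+\alpha}$. By Lemma \ref{bad}, we can apply Lemma \ref{chain} with $\rho=q^{-5}$. So typically every chain with contents in $\mathcal B$ has at most $6nq^{-5/2}$ members.

Suppose that both of these typical events occur, and take any optimal alignment. By \eqref{crowded}, all but $2nq^{-2}$ of its twins start at a position $i$ with $D_i\le K$. From these we can greedily select a separated family containing at least a fraction $1/K$ of them. List the selected twins from left to right and divide them into consecutive groups of $k$, with fewer than $k$ left over.

Each group spans a box, running from its first match to its last, and these boxes form a chain. The alignment restricted to such a box is optimal for that box, so the content of the box is bad. At most $2nq^{-1-\alpha}$ of the boxes have a side longer than $q^{1+\alpha}$, and the others have contents in $\mathcal B$. The total number of twins is therefore at most
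$$
2nq^{-2}+Kk\big(1+2nq^{-1-\alpha}+6nq^{-5/2}\big),
$$
which is at most $Cnq^{-1-\alpha/2}$ for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDJ} Baik, J., Deift, P. and Johansson, K. (1999). On the distribution of the length of the longest increasing subsequence of random permutations. {\em J. Amer. Math. Soc.} {\bf 12}, 1119--1178.

\bibitem{BM} Bonetto, F. and Matzinger, H. (2006). Fluctuations of the longest common subsequence in the asymmetric case of 2- and 3-letter alphabets. {\em ALEA} {\bf 2}, 195--216.

\bibitem{CS} Chv\'atal, V. and Sankoff, D. (1975). Longest common subsequences of two random sequences. {\em J. Appl. Probab.} {\bf 12}, 306--315.

\bibitem{GR} Goldstein, L. and Rinott, Y. (1996). Multivariate normal approximations by Stein's method and size bias couplings. {\em J. Appl. Probab.} {\bf 33}, 1--17.

\bibitem{HI} Houdr\'e, C. and I\c{s}lak, \"U. (2023). A central limit theorem for the length of the longest common subsequences in random words. {\em Electron. J. Probab.} {\bf 28}.

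\bibitem{HM} Houdr\'e, C. and Ma, J. (2016). On the order of the central moments of the length of the longest common subsequences in random words. In {\em High Dimensional Probability VII}, Birkh\"auser, 105--136.

\bibitem{JLR} Janson, S., \L uczak, T. and Ruci\'nski, A. (2000). {\em Random Graphs.} Wiley, New York.

\bibitem{Jo} Johansson, K. (2000). Transversal fluctuations for increasing subsequences on the plane. {\em Probab. Theory Related Fields} {\bf 116}, 445--456.

\bibitem{KLM} Kiwi, M., Loebl, M. and Matou\v{s}ek, J. (2005). Expected length of the longest common subsequence for large alphabets. {\em Adv. Math.} {\bf 197}, 480--498.

\bibitem{LM} Lember, J. and Matzinger, H. (2009). Standard deviation of the longest common subsequence. {\em Ann. Probab.} {\bf 37}, 1192--1235.

\bibitem{NP} Newman, C. M. and Piza, M. S. T. (1995). Divergence of shape fluctuations in two dimensions. {\em Ann. Probab.} {\bf 23}, 977--1005.

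\bibitem{Pen} Penrose, M. D. (2009). Normal approximation for isolated balls in an urn allocation model. {\em Electron. J. Probab.} {\bf 14}.

\bibitem{St} Steele, J. M. (1986). An Efron--Stein inequality for nonsymmetric statistics. {\em Ann. Statist.} {\bf 14}, 753--758.

\bibitem{Ta} Talagrand, M. (1995). Concentration of measure and isoperimetric inequalities in product spaces. {\em Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 81}, 73--205.

\bibitem{Wa} Waterman, M. S. (1994). Estimating statistical significance of sequence alignments. {\em Phil. Trans. R. Soc. Lond. B} {\bf 344}, 383--390.

\end{thebibliography}
\end{document}
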